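\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{The Asymptotic Fixed Point Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\bf R}}
\newcommand{\Sph}{{\bf S}}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{A counterexample to the asymptotic fixed point conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A continuous map $f$ of the closed unit ball of Hilbert space to itself is
constructed such that $f\circ f$ is compact and $f$ has no fixed point. This
disproves the asymptotic fixed point conjecture and contradicts a published
theorem of Cauty. More generally, for each $N\geq 2$, every closed convex
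subset of a Fr\'echet space that is not locally compact has a self-map $f$
such that $f^N$ is compact and $f,\ldots ,f^{N-1}$ are fixed point free. The
map is obtained, by means of a transfer, from a coincidence-free pair of maps
to a Euclidean space. It follows that the Lefschetz theorem, the mod $p$
theorem and the commutativity of the fixed point index do not extend to maps
that are only assumed to have a compact iterate.
\end{abstract}
\maketitle

\section{Introduction.}

An asymptotic fixed point theorem finds a fixed point of a map from a
hypothesis on its iterates. Call a map {\it compact} if its image lies in a
compact subset of its target. The basic problem of the subject is the
following.

\begin{conjecture}
Let $C$ be a nonempty closed bounded convex subset of a Banach space and let
$f:C\rightarrow C$ be continuous. If $f^N$ is compact for some $N$, then $f$
has a fixed point.
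\end{conjecture}

For $N=1$ this is Schauder's theorem. For $N\geq 2$ the problem grew out of
the work of Browder \cite{Browder59}; its history is told in
\cite{MPN,Steinlein15}. Let $K$ be the closure of $f^N(C)$. The classical
positive results fall into two groups.

\begin{description}
\item[Case 1] The map $f$ itself is compact, or is a strict set-contraction,
near $K$. See Browder \cite{Browder70}, Nussbaum \cite{Nuss72} and Fournier
\cite{Fournier}.

\item[Case 2] The map $f$ is continuously Fr\'echet differentiable near $K$.
See Nussbaum \cite{Nuss77} and Mallet-Paret and Nussbaum \cite{MPN}.
\end{description}

Two reductions were proposed for the general case. Steinlein
\cite{Steinlein84} sought to derive it from estimates for the genus of the
sets $\Fix (f^p)$, $p$ prime. Horn \cite{Horn} conjectured that two commuting
self-maps of a compact convex set always have a coincidence, which would also
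suffice. Temur \cite{Temur} has recently disproved Horn's conjecture. This
does not decide the problem, because Horn's statement is the stronger one.

A proof of the general case was published by Cauty \cite{Cauty}, as a
consequence of a Lefschetz-Hopf theorem for maps with a compact iterate. The
conjecture, in the form above, is quoted as his theorem in
\cite[Section 1]{Temur}.

We show that the conjecture is false, already for $N=2$ and the unit ball of
Hilbert space. {\it Our result is therefore incompatible with Cauty's.} We have
not examined the argument of \cite{Cauty} and do not point to a faulty step in
it. Instead we give the counterexample by formulas that can be checked
directly. For the Hilbert ball the only outside facts used are the standard
properties of the degree of maps $\Sph ^3\rightarrow \Sph ^3$ and the Tietze
extension theorem. The example has no bearing on the case $N=1$, in
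particular on Cauty's work on Schauder's problem in non-locally convex spaces.

The method has an analogue in the coincidence theory of Saveliev \cite{Sav}. He
considers pairs
$$
P,Q:\text{arbitrary space}\longrightarrow \text{manifold}
$$
and asks nothing of the domain. All that is needed is a wrong-way homomorphism
$P_{!}$, the {\it transfer}, and then $Q_{*}P_{!}$ takes the place of a
self-map. He uses this to produce coincidences. Here we first build a pair {\it without} coincidences. Its domain is,
up to a small thickening, a union of manifolds crossing each other. We then
construct a continuous map, also called a transfer, so that the composition ``$Q$ after
the transfer'' becomes an actual self-map of a space of sequences.

For $N=2$ the construction runs as follows. There are commuting maps
$t,g:\R ^5\rightarrow \R ^5$ such that $g$ is bounded and $t$ moves every point
by a definite amount. On sequences of pairs
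$z=(a_m,b_m)_{m\geq 0}$, $a_m,b_m\in \R ^5$, put
$$
(Tz)_m=(b_{m+1},g(a_{m+1})).
$$
Then $T^2$ applies $g$ to every entry, so it is compact. Now require that for
each $m$ {\it at least one} of the equations
$$
b_{m+1}=t(a_m),\qquad g(a_{m+1})=t(b_m)
$$
hold up to a small error. The map $T$ preserves this requirement, and no fixed
point of $T$ satisfies it. On the other hand, the first equation can always be
solved for $b_{m+1}$. This is the transfer. It yields a continuous map $r$
that corrects an arbitrary sequence to one satisfying the requirement, and the
counterexample is $f=Tr$.

Three ingredients are borrowed. The maps $t,g$ are built from the
equivariant map of degree zero found by Conner and Floyd \cite{CF}. The passage
from a commuting ladder of maps to a shift on an infinite product is used by
Temur \cite{Temur}, who starts from a ladder of Oversteegen and Rogers
\cite{OR}. The cyclic $N$th root of a map in Section \ref{Ladder} is a standard
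device, associated with Fuller.

The main results are stated in Section \ref{MainResults}. Section
\ref{Transfer} turns a pair with transfers into a single map (Theorem
\ref{conversion}), and Section \ref{Convex} derives the main theorem. Its
consequences are collected in Section \ref{Corollaries}. The pair itself
(Theorem \ref{existence}) is constructed in Sections \ref{Commuting} and
\ref{Ladder}. In the last section we write out the case $N=2$ and apply it to
the fixed point index.

\section{Main Results.\label{MainResults}}

All maps are continuous, $|\cdot |$ is the Euclidean norm, and $\Fix (f)$ is the
fixed point set of $f$. For a space $Y$, let $Y^\infty $ be the space of
sequences $z=(z_m)_{m\geq 0}$ in $Y$ with the product topology. We identify
$(\R ^n)^\infty $ with the Fr\'echet space $\R ^\infty $. A self-map of
$\R ^\infty $ is called {\it smooth} if each of its coordinates is a $C^\infty $
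function of finitely many coordinates.

\begin{definition}
\label{defladder}A {\it ladder with transfers} on $Y=\R ^n$ consists of a map
$\sigma :Y\rightarrow Y$, sets $\Gamma _m\subset Y\times Y$ and maps
$\rho _m:Y\times Y\rightarrow Y$, $m\geq 0$, such that

\begin{description}
\item[(T1)] $(y,\rho _m(y,y'))\in \Gamma _m$ for all $y,y'\in Y$;

\item[(T2)] if $(y,y')\in \Gamma _{m+1}$, then
$\rho _m(\sigma (y),\sigma (y'))=\sigma (y')$.
\end{description}

\noindent The ladder is {\it smooth} if $\sigma $ and all $\rho _m$ are
$C^\infty $.
\end{definition}

No topological condition is imposed on the sets $\Gamma _m$. From (T1) and (T2)
we get
\begin{equation}
(\sigma \times \sigma )(\Gamma _{m+1})\subset \Gamma _m.  \label{step}
\end{equation}
The {\it pair of the ladder} is
$$
P,Q:\Gamma _0\longrightarrow Y,\qquad P(y,y')=y,\quad Q(y,y')=\sigma (y').
$$
A $k${\it -cycle} of the ladder is a family $\gamma _j\in \Gamma _0$,
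$j\in {\bf Z}/k{\bf Z}$, with $Q(\gamma _j)=P(\gamma _{j+1})$ for all $j$. Thus a
$1$-cycle is a coincidence of $(P,Q)$.

The next three theorems are proved in Sections \ref{Transfer}, \ref{Ladder} and
\ref{Convex}, in this order.

\begin{theorem}
\label{conversion}Every ladder with transfers on $Y$ determines a map
$f:Y^\infty \rightarrow Y^\infty $ such that, for each $k\geq 1$,

\begin{description}
\item[(a)] $f^k(Y^\infty )\subset (\sigma ^k(Y))^\infty $;

\item[(b)] if $f^k$ has a fixed point, then the ladder has a $k$-cycle.
\end{description}

\noindent If the ladder is smooth, so is $f$.
\end{theorem}

\begin{theorem}
\label{existence}For each $N\geq 2$ there is a smooth ladder with transfers on
$\R ^{5N}$ such that $\sigma ^N$ is compact and there are no $k$-cycles for
$1\leq k<N$.
\end{theorem}

Together they lead to our main theorem.

\begin{theorem}
\label{main}Let $N\geq 2$, and let $C$ be a closed convex subset of a Fr\'echet
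space that is not locally compact, for example the closed unit ball of an
infinite-dimensional Banach space. Then there is a map $f:C\rightarrow C$ such
that $f^N$ is compact and
$$
\Fix (f^k)=\emptyset ,\qquad k=1,\ldots ,N-1.
$$
For $C=\R ^\infty $ the map can be chosen smooth.
\end{theorem}

The range of $k$ cannot be enlarged: for $k\geq N$ the map $f^k$ is compact, so
it has a fixed point by the Schauder-Tychonoff theorem. Neither can the class
of sets $C$, see Corollary \ref{dichotomy}.

\section{The Transfer and Theorem \ref{conversion}.\label{Transfer}}

Fix a ladder with transfers on $Y$, and let
$$
X=\{z\in Y^\infty :(z_m,z_{m+1})\in \Gamma _m\text{ for all }m\geq 0\}.
$$
Define $T,r:Y^\infty \rightarrow Y^\infty $ by
$$
(Tz)_m=\sigma (z_{m+1});\qquad (rz)_0=z_0,\quad
(rz)_{m+1}=\rho _m((rz)_m,z_{m+1}).
$$
Each entry of $Tz$ and of $rz$ is a continuous function of finitely many entries
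of $z$. Hence $T$ and $r$ are continuous, and they are smooth if the ladder is.

\begin{lemma}
\label{three}We have $r(Y^\infty )\subset X$, $T(X)\subset X$, and $rw=w$ for all
$w\in T(X)$.
\end{lemma}

\begin{proof}
The first inclusion is (T1). Let $w=Tz$, $z\in X$. Then
$$
(w_m,w_{m+1})=(\sigma (z_{m+1}),\sigma (z_{m+2})),\qquad
(z_{m+1},z_{m+2})\in \Gamma _{m+1}.
$$
So $w\in X$ by (\ref{step}), and $\rho _m(w_m,w_{m+1})=w_{m+1}$ by (T2). The last
identity gives $(rw)_m=w_m$ by induction on $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conversion}]
Let $f=Tr$. By Lemma \ref{three}, for $k\geq 1$ the image of $T^kr$ lies in
$T(X)$, where $r$ is the identity. Therefore, by induction,
$$
f^k=T^kr,\qquad k\geq 1.
$$
Since $(T^kz)_m=\sigma ^k(z_{m+k})$, this proves (a).

Suppose $f^kz=z$. Then $z\in T(X)\subset X$, so $rz=z$ and $T^kz=z$. All the
points $T^jz$ lie in $X$, hence
$$
\gamma _j=((T^jz)_0,(T^jz)_1)\in \Gamma _0,\qquad j\in {\bf Z}/k{\bf Z}.
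$$
Finally, $Q(\gamma _j)=\sigma ((T^jz)_1)=(T^{j+1}z)_0=P(\gamma _{j+1})$, which
proves (b).
\end{proof}

The formula $f=Tr$ is the counterpart, for maps, of the endomorphism
$Q_{*}P_{!}$ of \cite{Sav}. The rest of this section is not needed for the
counterexample. It shows what the coincidence theorem of \cite{Sav} forces on
a ladder, and so how much room there is for Theorem \ref{existence}.

\begin{proposition}
\label{savel}\cite[Corollary 5.1]{Sav} Let $S$ be a compact connected oriented
$n$-manifold, $(Z,Z')$ any topological pair, and
$P:(Z,Z')\rightarrow (S,\partial S)$, $Q:Z\rightarrow S$ maps. Suppose that $Q$
induces zero in reduced rational homology and that

\begin{description}
\item[(A)] $P_{*}:H_n(Z,Z';{\bf Q})\rightarrow H_n(S,\partial S;{\bf Q})$ is not
zero.
\end{description}

\noindent Then $P$ and $Q$ have a coincidence.
\end{proposition}

\begin{corollary}
\label{forced}If $\sigma ^k$ is compact, then the ladder has a $k$-cycle.
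\end{corollary}

\begin{proof}
Take a closed ball $S\supset \sigma ^k(Y)$. Let $Z$ be the set of all
$(y_0,\ldots ,y_k)$ with $y_0\in S$ and $(y_m,y_{m+1})\in \Gamma _m$ for $m<k$.
Define $P_k,Q_k:Z\rightarrow S$ by $P_k=y_0$ and $Q_k=\sigma ^k(y_k)$, and let
$Z'=P_k^{-1}(\partial S)$. The recursion $y_{m+1}=\rho _m(y_m,0)$ gives a right
inverse of $P_k$, so (A) holds. As $S$ is contractible, Proposition \ref{savel}
gives a point of $Z$ with $y_0=\sigma ^k(y_k)$. By (\ref{step}), the points
$\gamma _j=(\sigma ^j(y_j),\sigma ^j(y_{j+1}))$, $0\leq j<k$, form a $k$-cycle.
\end{proof}

Theorem \ref{existence} says that compactness of $\sigma ^N$ forces no cycles
other than those of length $k\geq N$ found in this way.

\section{The Main Theorem and Convex Sets.\label{Convex}}

Theorems \ref{conversion} and \ref{existence} take care of $C=\R ^\infty $. To
pass to other convex sets we need two facts.

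\begin{lemma}
\label{embed}There is a closed embedding of $\R ^\infty $ into $\ell ^2$ whose
image lies in the unit ball.
\end{lemma}

\begin{proof}
Identify $\ell ^2$ with the Hilbert sum of countably many copies of $L^2(\R )$,
and let
$$
e(x)=\left( 2^{-m-1}{\bf 1}_{[x_m,x_m+1]}\right) _{m\geq 0}.
$$
Then $\Vert e(x)\Vert ^2=1/3$ and
$$
\Vert e(x)-e(x')\Vert ^2=2\sum_{m\geq 0}4^{-m-1}\min \{|x_m-x_m'|,1\}.
$$
Thus $\Vert e(x)-e(x')\Vert $ is a complete metric on $\R ^\infty $ that induces
the product topology. Hence $e$ is an embedding with closed image.
\end{proof}

The second fact is due to Klee, Dobrowolski and Toru\'nczyk in the separable
case and to Banakh and Cauty in general. It is not needed when $C$ is $\ell ^2$
or its unit ball.

\begin{proposition}
\label{classif}\cite[Theorem 3]{BC} A closed convex subset of a Fr\'echet space
that is not locally compact is homeomorphic to an infinite-dimensional Hilbert
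space.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{conversion} to the ladder of Theorem \ref{existence}. We get
a smooth map $f:\R ^\infty \rightarrow \R ^\infty $. By (a), the image of $f^N$
lies in a product of compact sets, so $f^N$ is compact. By (b), $f^k$ has no
fixed points for $1\leq k<N$.

For a general $C$, Lemma \ref{embed} and Proposition \ref{classif} give a closed
embedding $e:\R ^\infty \rightarrow C$. Extend each coordinate of $e^{-1}$ over
$C$ by the Tietze theorem. This gives a map $\pi :C\rightarrow \R ^\infty $ with
$\pi e=Id$. Let
\begin{equation}
F=ef\pi :C\longrightarrow C.  \label{transport}
\end{equation}
Then $F^k=ef^k\pi $ for all $k\geq 1$. Hence $F^N$ is compact and
$\Fix (F^k)=e(\Fix (f^k))$, so $F$ is the required map.
\end{proof}

\section{Corollaries.\label{Corollaries}}

\subsection{Convex Sets.}

We use the following form of Case 1.

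\begin{proposition}
\label{fournier}\cite{Fournier}, \cite[\S 15]{GD} Let $C$ be a metrizable
absolute retract and $f:C\rightarrow C$ a map with a compact iterate. If every
point of $C$ has a neighborhood on which $f$ is compact, then $f$ has a fixed
point.
\end{proposition}

\begin{corollary}
\label{dichotomy}Let $C$ be a nonempty closed convex subset of a Fr\'echet space
and let $N\geq 2$. Then every map $f:C\rightarrow C$ with $f^N$ compact has a
fixed point if and only if $C$ is locally compact.
\end{corollary}

\begin{proof}
The set $C$ is an absolute retract by Dugundji's theorem. If it is locally
compact, Proposition \ref{fournier} applies. Otherwise Theorem \ref{main} does.
\end{proof}

A closed bounded convex subset of a Banach space is locally compact only if it
is compact, since a homothety shrinks it into any relative neighborhood of one
of its points. So the conjecture holds for a given set $C$ only when $C$ is
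compact, and then it is just Schauder's theorem.

Compact maps are condensing. Hence the variants of the conjecture in which
$f^N$ is assumed to be condensing, or a strict set-contraction, are false as
well.

\subsection{The Lefschetz Number.}

Every self-map of a convex set has Lefschetz number $1$. Therefore we have

\begin{corollary}
\label{lefschetz}There is a fixed point free self-map of a complete separable
absolute retract whose square is compact and whose Lefschetz number is $1$.
\end{corollary}

In particular, no fixed point index on the class of all maps with a compact
iterate can both equal the Lefschetz number and vanish in the absence of fixed
points.

\subsection{The Mod $p$ Theorem.}

Let $p$ be a prime. The theorem of Zabre\u{\i}ko and Krasnosel'ski\u{\i}
\cite{ZK} and Steinlein \cite{Steinlein72} says that, under suitable compactness
assumptions on $f$, the indices of $f^p$ and $f$ are congruent modulo $p$. In
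particular, $p$ divides the index of $f^p$ if $f$ has no fixed points. The last
statement makes sense as soon as $f^p$ is compact, but it is not true in that
generality.

\begin{corollary}
\label{modp}There is a fixed point free map $f:\ell ^2\rightarrow \ell ^2$ such
that, for every prime $p$, the map $f^p$ is compact and has Leray-Schauder index
$1$.
\end{corollary}

\begin{proof}
Take $N=2$ and $C=\ell ^2$ in Theorem \ref{main}. Each $f^p$ is compact and is
joined to a constant by the compact homotopy $sf^p$, $0\leq s\leq 1$.
\end{proof}

\subsection{Regularity.}

Since the example on $\R ^\infty $ is smooth, Case 2 does not carry over from
Banach spaces to Fr\'echet spaces. On the Hilbert ball we claim only
continuity. We do not know whether a counterexample on the ball can be
Lipschitz.

\section{A Commuting Pair of Maps.\label{Commuting}}

This section and the next contain the proof of Theorem \ref{existence}. Fix a
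$C^\infty $ function $\beta :\R \rightarrow [0,1]$ with
$$
\beta (s)=0\text{ for }s\leq 1/2,\qquad \beta (s)=1\text{ for }s\geq 3/4.
$$
Fix also an integer $M\geq 2$, and define a linear isometry $\tau $ of
$\R ^4={\bf C}^2$ by
$$
\tau (v,w)=(e^{2\pi i/M}v,\ e^{2\pi i/(M+1)}w).
$$
For $1\leq k<l$ we have $|e^{2\pi ik/l}-1|\geq 2\sin (\pi /l)\geq 4/l$. Therefore
\begin{equation}
|\tau ^kx-x|\geq \frac{4|x|}{M+1},\qquad x\in \R ^4,\ 1\leq k<M.  \label{moves}
\end{equation}

\begin{lemma}
\label{cf}(cf. Conner and Floyd \cite{CF}) There is a $C^\infty $ map
$h:\Sph ^3\rightarrow \Sph ^3$ of degree $0$ with $h\tau =\tau h$.
\end{lemma}

\begin{proof}
The maps
$$
h_1(v,w)=\frac{(v^{M+1},w)}{|(v^{M+1},w)|},\qquad
h_2(v,w)=\frac{(v,w^{M+2})}{|(v,w^{M+2})|}
$$
of $\Sph ^3$ commute with $\tau $ and have degrees $M+1$ and $M+2$. Identify
$(v,w)$ with the quaternion $x=v+w{\bf j}$, and let
$$
h(x)=h_1(x)\,h_2(x)^{-1}x.
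$$
Degrees add under pointwise multiplication in the group $\Sph ^3$. So $h$ has
degree $(M+1)-(M+2)+1=0$.

Next, $e^{i\theta }(v+w{\bf j})e^{i\phi }=e^{i(\theta +\phi )}v+e^{i(\theta -\phi
)}w{\bf j}$. Hence $\tau x=\xi x\eta $ for suitable unit complex numbers
$\xi ,\eta $, and
$$
h(\tau x)=(\xi h_1(x)\eta )(\xi h_2(x)\eta )^{-1}(\xi x\eta )=\xi h(x)\eta
=\tau h(x).
$$
\end{proof}

\begin{lemma}
\label{family}There is a $C^\infty $ Lipschitz map
$G:\R ^4\times \R \rightarrow \Sph ^3$ such that

\begin{description}
\item[(i)] $G(\tau x,s+1)=\tau G(x,s)$ for all $x,s$;

\item[(ii)] $G(x,s)=h(h(x/|x|))$ whenever $|x|\geq 1/2$.
\end{description}
\end{lemma}

\begin{proof}
By Hopf's theorem $h$ is smoothly homotopic to a constant. So there is a
$C^\infty $ map $E:\R ^4\rightarrow \Sph ^3$ with $E(x)=h(x/|x|)$ for
$|x|\geq 1/2$. Its derivative is bounded. For $l\in {\bf Z}$ let
$E_l=\tau ^lE\tau ^{-l}$. Then
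\begin{equation}
E_{l+1}\tau =\tau E_l,\qquad E_l(x)=h(x/|x|)\text{ for }|x|\geq 1/2,  \label{El}
\end{equation}
the second identity because $h$ commutes with $\tau $. For $l\leq s\leq l+1$ put
$$
G(x,s)=E_l\bigl( (1-\beta (s-l))E_l(x)+\beta (s-l)E_{l+1}(x)\bigr) .
$$
Every $E_l$ takes values in $\Sph ^3$ and equals $h$ on $\Sph ^3$. Hence the
formulas for the intervals $[l-1,l]$ and $[l,l+1]$ both give
$G(x,s)=h(E_l(x))$ when $|s-l|\leq 1/4$. Thus $G$ is well defined and
$C^\infty $. The derivatives of the maps $E_l$ have a common bound, so $G$ is
Lipschitz.

Property (i) follows from the first identity in (\ref{El}) and the linearity of
$\tau $. Property (ii) follows from the second.
\end{proof}

\begin{proposition}
\label{pair}There are $C^\infty $ maps $t,g:\R ^5\rightarrow \R ^5$ such that

\begin{description}
\item[(a)] $g$ is bounded and Lipschitz;

\item[(b)] $gt=tg$;

\item[(c)] for $1\leq k<M$ there is no family $u_j\in \R ^5$,
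$j\in {\bf Z}/k{\bf Z}$, with $|u_{j+1}-t(u_j)|\leq M^{-2}$ for all $j$.
\end{description}
\end{proposition}

\begin{proof}
For $(x,s)\in \R ^4\times \R $ let
$$
t(x,s)=(\tau x,\ s+1-\beta (|x|)),\qquad g(x,s)=(G(x,s),0).
$$
Then (a) is clear.

Since $|G(x,s)|=1$ and $\beta (1)=1$, we have $tg(x,s)=(\tau G(x,s),0)$. So (b)
amounts to
$$
G(\tau x,\ s+1-\beta (|x|))=\tau G(x,s).
$$
For $|x|\leq 1/2$ this is Lemma \ref{family}(i). For $|x|\geq 1/2$ it follows
from Lemma \ref{family}(ii) and $h\tau =\tau h$.

Suppose $u_j=(x_j,s_j)$ is a family as in (c). Then
$|x_{j+1}-\tau x_j|\leq M^{-2}$ for all $j$. As $\tau $ is an isometry, going
once around the cycle gives $|x_j-\tau ^kx_j|\leq kM^{-2}$. By (\ref{moves}),
$$
|x_j|\leq \frac{k(M+1)}{4M^2}<\frac 14.
$$
Hence $\beta (|x_j|)=0$, and $s_{j+1}\geq s_j+1-M^{-2}>s_j$ for every
$j\in {\bf Z}/k{\bf Z}$. This is impossible.
\end{proof}

\section{The Ladder and Theorem \ref{existence}.\label{Ladder}}

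Let $N\geq 2$. Take $t,g$ from Proposition \ref{pair} for some $M\geq N$, let
$L\geq 1$ be a Lipschitz constant of $g$, and put
$$
\varepsilon _m=M^{-2}(2L)^{-m},\qquad m\geq 0.
$$
Let $Y=(\R ^5)^N$. We write its points as $y=(y^1,\ldots ,y^N)$ and let $t$ act
on $Y$ componentwise. Define $\sigma :Y\rightarrow Y$ by
$$
\sigma (y^1,\ldots ,y^N)=(y^2,\ldots ,y^N,g(y^1)).
$$
Then
\begin{equation}
\sigma t=t\sigma ,\qquad \sigma ^N(y)=(g(y^1),\ldots ,g(y^N)).  \label{root}
\end{equation}
For $\delta >0$ let
$$
\begin{array}{l}
W(\delta )=\{d\in Y:|d^i|>\delta \text{ for at most one }i\}, \\[3pt]
\Gamma (\delta )=\{(y,y')\in Y\times Y:\sigma (y')-t(y)\in W(\delta )\}.
\end{array}
$$
The sets of our ladder are $\Gamma _m=\Gamma (\varepsilon _m)$.

\begin{lemma}
\label{invariance}$(\sigma \times \sigma )(\Gamma (\delta ))\subset
\Gamma (L\delta )$.
\end{lemma}

\begin{proof}
Suppose $u-v\in W(\delta )$. The components of $\sigma (u)-\sigma (v)$ are
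$$
u^2-v^2,\ \ldots ,\ u^N-v^N,\ g(u^1)-g(v^1),
$$
so $\sigma (u)-\sigma (v)\in W(L\delta )$. For $(y,y')\in \Gamma (\delta )$ apply
this to $u=\sigma (y')$ and $v=t(y)$. By (\ref{root}),
$$
\sigma (\sigma (y'))-t(\sigma (y))=\sigma (u)-\sigma (v)\in W(L\delta ).
$$
\end{proof}

The next lemma provides the transfer. The last component of $\sigma (y')$ passes
through $g$ and cannot be prescribed, but the other components can. This is
the reason for allowing one exception in the definition of $W(\delta )$.

\begin{lemma}
\label{transfer}For each $\delta >0$ there is a $C^\infty $ map
$\rho :Y\times Y\rightarrow Y$ such that

\begin{description}
\item[(i)] $(y,\rho (y,y'))\in \Gamma (\delta )$ for all $y,y'\in Y$;

\item[(ii)] $\rho (y,y')=y'$ for $(y,y')\in \Gamma (\delta /2)$.
\end{description}
\end{lemma}

\begin{proof}
Define a $C^\infty $ function $\lambda :Y\rightarrow [0,1]$ by
$$
\lambda (d)=\prod_{1\leq i<j\leq N}\bigl( 1-\beta (|d^i|/\delta )\,
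\beta (|d^j|/\delta )\bigr) .
$$
It equals $1$ on $W(\delta /2)$ and $0$ outside $W(\delta )$. Given $y,y'$, put
$d=\sigma (y')-t(y)$ and
$$
\rho (y,y')=\bigl( (y')^1,\ t(y^1)+\lambda (d)d^1,\ \ldots ,\
t(y^{N-1})+\lambda (d)d^{N-1}\bigr) .
$$
For $i<N$ we have $d^i=(y')^{i+1}-t(y^i)$. So $\rho (y,y')=y'$ when
$\lambda (d)=1$, which proves (ii). Further,
$$
\sigma (\rho (y,y'))-t(y)=(\lambda (d)d^1,\ldots ,\lambda (d)d^{N-1},d^N).
$$
If $d\in W(\delta )$, this vector lies in $W(\delta )$ because no component has
grown. If $d\notin W(\delta )$, it lies in $W(\delta )$ because all its components
but the last are zero. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Let $\rho _m$ be the map of Lemma \ref{transfer} for $\delta =\varepsilon _m$.
Then (T1) holds. By Lemma \ref{invariance},
$$
(\sigma \times \sigma )(\Gamma _{m+1})\subset \Gamma (L\varepsilon _{m+1})
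=\Gamma (\varepsilon _m/2),
$$
so (T2) holds by Lemma \ref{transfer}(ii). The ladder is smooth. The map
$\sigma ^N$ is compact by (\ref{root}), since $g$ is bounded.

Suppose $\gamma _j=(y_j,y_j')$, $j\in {\bf Z}/k{\bf Z}$, is a $k$-cycle with
$1\leq k<N$. Then $y_{j+1}=\sigma (y_j')$, and therefore
$$
y_{j+1}-t(y_j)\in W(M^{-2})\quad \text{for all }j.
$$
Each of these $k$ vectors has at most one component of norm greater than
$M^{-2}$. Since $k<N$, there is an index $i$ such that
$$
|y_{j+1}^i-t(y_j^i)|\leq M^{-2}\quad \text{for all }j.
$$
As $k<N\leq M$, this contradicts Proposition \ref{pair}(c).
\end{proof}

\section{The Case $N=2$ and the Fixed Point Index.\label{Index}}

\begin{example}
\label{two}Take $N=2$ and $M=3$, so that $\varepsilon _m=(2L)^{-m}/9$. Write
$z_m=(a_m,b_m)\in \R ^5\times \R ^5$. Then the map of Theorem \ref{conversion} is
$$
(fz)_m=(\tilde b_{m+1},\ g(a_{m+1})),
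$$
where $\tilde b_0=b_0$ and
$$
\begin{array}{l}
\tilde b_{m+1}=(1-\theta _m)\,b_{m+1}+\theta _m\,t(a_m), \\[5pt]
\theta _m=\beta \bigl( |b_{m+1}-t(a_m)|/\varepsilon _m\bigr) \,
\beta \bigl( |g(a_{m+1})-t(\tilde b_m)|/\varepsilon _m\bigr) .
\end{array}
$$
It has no fixed points, and $(f^2z)_m=(g(a_{m+2}),\ g(\tilde b_{m+2}))$.
\end{example}

The commutativity property of the fixed point index says that $\varphi \psi $
and $\psi \varphi $ have equal indices at corresponding sets of fixed points. It
holds when one of the two maps is compact, see \cite[\S 12]{GD}. Both indices are
defined as soon as the two compositions are compact. Example \ref{two} shows that
they may then differ, even for $\varphi =\psi $.

\begin{theorem}
\label{commut}There is a map $F:\ell ^2\rightarrow \ell ^2$ such that $F^2$ is
compact, $\Fix (F^2)$ is the union of two disjoint compact sets interchanged by
$F$, and the Leray-Schauder indices of $F^2$ at these two sets are different.
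\end{theorem}

\begin{proof}
Let $f$ be the map of Example \ref{two}. The set $\Fix (f^2)$ is compact and
$f$-invariant. It lies in $T(X)\subset X$, and $f=T$ on $T(X)$. So for
$z\in \Fix (f^2)$ we have
$$
d(z):=(fz)_0-t(z_0)=\sigma (z_1)-t(z_0)\in W(1/9).
$$
Hence $\Fix (f^2)$ is the union of the compact sets
$$
A_i=\{z\in \Fix (f^2):|d(z)^i|\leq 1/9\},\qquad i=1,2.
$$
The points $z$ and $fz$ cannot lie in the same $A_i$. Otherwise the $i$th
components of $z_0$ and $(fz)_0$ would form a family excluded by Proposition
\ref{pair}(c), with $k=2$ and $M=3$. It follows that $A_1$ and $A_2$ are disjoint
and that $f$ interchanges them.

Now define $F$ on $\ell ^2$ by (\ref{transport}). Then $\Fix (F^2)$ is the disjoint
union of $e(A_1)$ and $e(A_2)$, and $F$ interchanges these sets. The total index
of the compact map $F^2$ is $1$, as in Corollary \ref{modp}. By additivity, the
indices at $e(A_1)$ and $e(A_2)$ are two integers with sum $1$, so they are not
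equal.
\end{proof}

\end{document}
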